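\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{mainthm}{Theorem \ref{th:main}}
\newtheorem*{maincor}{Corollary \ref{cor:main}}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqdef}{\triangleq}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Local Moves on a Torus]{Local Moves Connect Almost All Domino Tilings of a Torus With Equal Flux}
\author{Claude}
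\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

A domino tiling of the torus $(\Z/n\Z)^d$ is a perfect matching of its nearest-neighbour graph. For $d\geq 3$, no fixed finite set of local moves connects all tilings with the same flux. We prove that a fixed finite set connects almost all of them. This holds in every dimension $d\geq3$, for $n$ divisible by a constant, and the exceptional proportion is stretched-exponentially small. After a bounded number of floors is added, flips and trits suffice. One step of the proof uses the correspondence between perfect matchings and permutations with restricted movement.

\section{Introduction}

This paper concerns the ergodicity of local dynamics for the dimer model in dimension $d\geq3$. A tiling of $\T_n\eqdef(\Z/n\Z)^d$, with $n$ even, is a perfect matching. A \emph{$K$-move} changes a tiling inside a cube of side $K$. The smallest examples are the \emph{flip}, which rotates two parallel dimers in a unit square, and the \emph{trit}, which rotates three mutually perpendicular dimers in a three-dimensional unit cube. Local moves preserve the flux, a vector in $\Z^d$.

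In the plane, connectivity under local moves is studied through height functions \cite{Thu}. These are not available for $d\geq3$. Freire, Klivans, Milet and Saldanha \cite{FKMS} found a tiling of a three-dimensional torus that has zero flux and admits no flip or trit. Larger moves do not remove such examples (see \cite[Section 3]{CSW} and Example~\ref{ex:frozen}). On the other hand, experiments reported in \cite[Section 4]{FKMS} indicate that \emph{most} tilings of zero flux lie in one component. This leaves the problem of whether some local dynamics is ergodic outside a negligible set.

The closest earlier results are the following. Three-dimensional tilings with equal flux are connected by flips and trits after sufficiently many refinements \cite{FKMS}. Saldanha \cite{Sal21} for $d=3$, and Klivans and Saldanha \cite{KS} for $d\geq4$, found giant components for cylinders whose base is fixed and whose height tends to infinity. For cubes of side $n$, Hartarsky, Lichev and Toninelli \cite{HLT} showed that every component under suitable local moves has at least $e^{cn^{d-2}}$ elements, out of $e^{\Theta(n^d)}$. A survey is given in \cite{KS25}. To our knowledge, no giant component was known for $\T_n$ with $d\geq3$, for any finite set of moves.

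\begin{mainthm}
For every $d\geq3$ there is an integer $K$ with the following property. For every sufficiently large multiple $n$ of $K$ there is a set $\cG_n$, containing all but a proportion $\exp(-n^{1/(4d)})$ of the tilings of $\T_n$, such that two tilings in $\cG_n$ are connected by $K$-moves if and only if they have the same flux.
\end{mainthm}

Let $M^{+\ell}$ denote the tiling obtained from $M$ by inserting $2\ell$ floors that contain no horizontal dimer.

\begin{maincor}
Let $n$ be a sufficiently large multiple of $K$.
\begin{enumerate}
\item All but a proportion $\exp(-\frac12n^{1/(4d)})$ of the tilings with zero flux are connected by $K$-moves to the columnar tiling.
\item There is $\ell$, depending only on $d$, such that $M^{+\ell}$ and $M'^{+\ell}$ are connected by flips and trits whenever $M,M'\in\cG_n$ have the same flux.
\end{enumerate}
\end{maincor}

In Section~\ref{sec:idle} each floor of a tiling is read as a set of particle hops on the base. This shows that a supply of idle floors lets flips and trits simulate large moves. In Section~\ref{sec:ent} a pair of tilings is read as one restricted permutation of $\Z^d$, by Elimelech's correspondence \cite{Eli}. Its orbits show that cubes carrying a large current are rare. Section~\ref{sec:calm} treats regions of small current, and Section~\ref{sec:main} uses those regions to produce the idle floors.

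\section{Preliminaries}

Throughout, $d\geq3$, and the underlying graph is $\Z^d$ or a torus $\prod_i\Z/n_i\Z$ with even sides. A vertex is black if its coordinate sum is even, and white otherwise. Distances are taken in the maximum norm. We write $[k]\eqdef\{0,\dots,k-1\}$, and a cube of side $k$ is a translate of $[k]^d$. The last direction is vertical, and \emph{floor} $t$ is the set $\{v:v_d=t\}$. The \emph{columnar} tiling matches floor $2t$ to floor $2t+1$ for all $t$. The letters $c,C$ denote positive constants that depend only on $d$, unless stated otherwise.

A \emph{fractional tiling} is a function $x$ from the edges to $[0,1]$ whose sum at each vertex is $1$. Tilings are identified with their indicator functions.

\begin{definition}
The current of $x$ from $v$ to $v+e_i$ is
\[ j_x(v,i)\eqdef\pm\Big(x(\{v,v+e_i\})-\frac1{2d}\Big), \]
with the plus sign when $v$ is black. For a flow $u$, put $u^k(v,i)\eqdef k^{-d}\sum_{y\in[k]^d}u(v+y,i)$. A tiling $M$ is $(k,\eps)$-calm at $v$ if $|j_M^k(v,i)|\leq\eps$ for all $i$.
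\end{definition}

The current is divergence-free. On a torus, the flux is the integer vector with entries
\[ \Flux_i(M)\eqdef\sum_{v:\,v_i=0}j_M(v,i)=\frac1{n_i}\sum_vj_M(v,i). \]
It is preserved by $K$-moves when $K<\min_in_i$.

\begin{example}\label{ex:frozen}
Split $\T_n$ into four slabs of $n/4$ floors. Match their black vertices in the directions $e_1,e_2,-e_1,-e_2$, respectively. The flux is zero. A cube of side $n/4$ sees at most two of these directions, say $e_1$ and $e_2$. Crossing a dimer from black to white then increases $v_1+v_2$, so every other edge of an alternating cycle must decrease it. The cycle therefore stays in one floor, where no such cycle exists. This tiling admits no $K$-move with $K\leq n/4$.
\end{example}

\begin{fact}\label{f:perm}\cite[Section 3.2]{Eli}
Given tilings $M_1,M_2$ of $\Z^d$, send each black vertex to its $M_1$-partner and each white vertex to its $M_2$-partner. This is a bijection from pairs of tilings to permutations of $\Z^d$ with displacements in $\{\pm e_1,\dots,\pm e_d\}$.
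\end{fact}

\begin{fact}\label{f:LR}\cite[Theorem 4.2]{Rue}
Under a measure of maximal entropy of a subshift of finite type, the configuration in a finite set, given the configuration outside it, is uniform among the admissible ones.
\end{fact}

Cut $\T_n$ into halves along two parallel hyperplanes that bisect edges. Given the dimers crossing the cut, the halves of a uniform tiling are independent uniform tilings of mirror-image regions. Hence the uniform measure $\PP$ is reflection positive, as in \cite{HL}, and the chessboard estimate applies.

\begin{fact}\label{f:chess}\cite[Theorem 4.1]{FILS}
Let $2k$ divide $n$, and partition $\T_n$ into the cubes $[k]^d+kv$. Consider a reflection-invariant property of the dimers inside a cube. If $\delta$ is the probability that all cubes have it, then $m$ given cubes all have it with probability at most $\delta^{m(k/n)^d}$.
\end{fact}

We also use two classical results. A finite bipartite graph with a fractional tiling has a tiling. A finite set $U\subseteq\Z^d$ has at least $c|U|^{1-1/d}$ boundary edges, and the same holds for the boundary edges inside a cube if $U$ fills at most half of that cube \cite{BL}.

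For a finitely supported flow $\alpha$, put $\langle u,\alpha\rangle\eqdef\sum_{v,i}u(v,i)\alpha(v,i)$. Let $\curl\alpha$ be its circulation around each unit square.

\begin{proposition}\label{p:smooth}
If $u$ is divergence-free and $|u|\leq1$, then $|\langle u-u^k,\alpha\rangle|\leq dk\|\curl\alpha\|_1$.
\end{proposition}

\begin{proof}
Fix $i$. We have
\[ \alpha(v+e_i,l)-\alpha(v,l)=\curl\alpha(v;i,l)+\big(\alpha(v+e_l,i)-\alpha(v,i)\big). \]
The last term is a gradient, so it is orthogonal to $u$. A unit translation of $\alpha$ therefore changes $\langle u,\alpha\rangle$ by at most $\|\curl\alpha\|_1$. Now average over the translations in $[k]^d$.
\end{proof}

\section{Restricted Permutations and Idle Floors}\label{sec:idle}

Write a torus as $D\times\Z/n_d\Z$, and call the elements of $D$ \emph{sites}. A tiling $M$ defines states $\eta_t\in\{0,1\}^D$ by
\begin{equation}\label{eq:state}
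\{(a,t),(a,t+1)\}\in M\iff
\begin{cases}\eta_t(a)=1&\text{if $(a,t)$ is black,}\\ \eta_t(a)=0&\text{if $(a,t)$ is white.}\end{cases}
\end{equation}
We think of the ones as particles. If $(a,t)$ lies in a vertical dimer, then $\eta_t(a)=\eta_{t-1}(a)$. A horizontal dimer in floor $t$ moves a particle from its black end to its white end, which was empty. We call such a dimer a \emph{hop}. Thus floor $t$ acts on $D$ by the restricted permutation that transposes the ends of its hops. Conversely, \eqref{eq:state} turns any cyclic sequence of such steps into a tiling.

Suppose that floor $t$ has a hop between $a$ and $b$, and floor $t-1$ has no hop at $a$ or $b$. Then both sites carry vertical dimers between floors $t-2$ and $t-1$, and two flips move the hop to floor $t-2$. We call this operation, or its inverse, a \emph{shift}.

A floor without hops is \emph{idle}. Two consecutive idle floors can be inserted or deleted without changing the flux. As in the work of Saldanha \cite{Sal22}, shifts move such a pair past any other floor. Moving it once around the torus translates the tiling by two floors. So, up to flips, $M^{+\ell}$ does not depend on where its $\ell$ pairs are inserted.

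\subsection{Creating Idle Floors}

A \emph{chain} is a sequence of hops in strictly increasing floors in which consecutive hops share a site. The next statement is a form of the Cartier--Foata normal form \cite{CF}.

\begin{proposition}\label{p:compress}
If $H\geq4$ consecutive floors contain no chain of $H-2$ hops, then flips within these floors make the top two of them idle.
\end{proposition}

\begin{proof}
Number the floors $1,\dots,H$, and shift hops down within them for as long as possible. In the end, every hop in a floor $t\geq3$ shares a site with a hop in floor $t-1$. A hop in one of the top two floors would give a chain of $H-2$ hops. Shifts preserve the order of hops that share a site, so these hops would have formed a chain at the start.
\end{proof}

\subsection{Simulating Large Moves}

\begin{proposition}\label{p:window}
There is $R_0$ such that the following holds for $R_0\leq R\leq\frac12\min_in_i$ and $\ell\geq R^{3d}$. If $M$ and $M'$ differ by an $R$-move, then $M^{+\ell}$ and $M'^{+\ell}$ are connected by flips and trits.
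\end{proposition}

\begin{proof}
Label the floors so that the move takes place in $Q_0\times\{1,\dots,R\}$, and insert the idle floors above floor $R$. Let $Q\subseteq D$ be the cube $Q_0$ enlarged by one in every direction. Let $I_t$ and $I'_t$ be the hops of $M$ and $M'$ in floor $t$ with both ends in $Q$. The remaining hops $E_t$ are common to both tilings and do not touch $Q_0$.

An \emph{item} is a set of disjoint hops whose starting sites have the same parity. A \emph{program} is a sequence of items that can be performed in order and leads from $\eta_0$ to $\eta_R$. We realize a program of at most $\ell/2$ items by placing them, in order, in distinct floors of the right parity among the $R+2\ell$ available floors. All its realizations are connected by shifts, since each can be pushed down to the lowest one. The following operations on programs can be carried out by flips and trits:
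\begin{enumerate}
\item splitting an item, or exchanging consecutive items with no common site;
\item inserting or deleting a hop followed by its reverse;
\item replacing a hop along one side of a square by three hops, one along each other side.
\end{enumerate}
Operation (1) uses shifts, and (2) uses shifts and one flip. For (3), let the square be $a,b,b',a'$ in cyclic order, and let the hop be $a\to b$. There are four cases.
\[
\begin{array}{c|c|c}
(\eta(a'),\eta(b'))&\text{three hops}&\text{after one move}\\ \hline
(0,0)&a\to a',\ a'\to b',\ b'\to b&a\to b,\ b\to b',\ b'\to b\\
(1,1)&b'\to b,\ a'\to b',\ a\to a'&a\to b,\ a'\to a,\ a\to a'\\
(0,1)&a\to a',\ b'\to b,\ a'\to b'&a\to b,\ b'\to a',\ a'\to b'\\
(1,0)&a'\to b',\ a\to a',\ b'\to b&a'\to b',\ b'\to a',\ a\to b
\end{array}
\]
In the first two rows, put the first two hops in consecutive floors. By \eqref{eq:state}, the fourth site carries a vertical dimer between these floors, and the move is a trit. In the last two rows, put $a\to a'$ and $b'\to b$ in one floor, and the move is a flip. In each row, (2) then leaves $a\to b$.

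A \emph{word} is a sequence of single hops in $Q$. We claim that two words $w,w'$ of length at most $L$, with the same initial and final states, are connected by (1)--(3) through words of length at most $CL|Q|$.

Define a Hamiltonian path of $Q$ recursively, by traversing successive layers alternately forwards and backwards along the path of one dimension less. Every edge off the path is a rung of a ladder whose two sides and last rung lie on the path. By (3), a hop along such an edge becomes at most $2|Q|+1$ hops along the path. So we may assume that both words use only the path.

By (2), $w$ is connected to $ww'^{-1}w'$. It remains to reduce a closed word on the path to the empty word. In a nonempty closed word, some edge is crossed in both directions. Choose two opposite hops on a common edge that are as close in the word as possible. No hop between them uses that edge. Hence the net number of crossings of each adjacent edge between them is zero, and by minimality these edges are not used either. The two hops can therefore be brought together and deleted. This proves the claim.

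The states $\eta_t$ and $\eta'_t$ agree outside $Q_0$ and have equally many particles. Choose a word $\beta_t$ in $Q_0$, of length at most $|Q|^2$, that leads from $\eta_t$ to $\eta'_t$. Take $\beta_0$ and $\beta_R$ empty. Split each $I_t$ and $I'_t$ into a word. By the claim and (1), we may replace
\[ E_tI_t\beta_t\quad\text{by}\quad E_t\beta_{t-1}I'_t,\quad\text{and then by}\quad\beta_{t-1}E_tI'_t. \]
Doing so for $t=R,\dots,1$ turns the program of $M$ into that of $M'$. Every program on the way has at most $CR^{3d-3}\leq\ell/2$ items.
\end{proof}

\section{Calm Tilings}\label{sec:calm}

In this section we cut a calm region into cells that are joined by few dimers.

\subsection{Screens}

\begin{definition}
A set $F$ of edges is a $q$-screen if it satisfies two conditions.
\begin{itemize}
\item The ends of every edge of $F$ are joined by a path of length at most $q$ that avoids $F$.
\item Some fractional tiling $x$ vanishes on $F$, takes values in $[1/q,1-1/q]$ elsewhere, and satisfies $|j_x^k|\leq q/k$ for all $k$.
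\end{itemize}
\end{definition}

The next proposition is a relative of the patching theorem of Chandgotia, Sheffield and Wolfram \cite{CSW}. We follow their idea of viewing an obstruction to tiling as a surface crossed by a large current.

\begin{proposition}\label{p:clear}
For every $q$ there are $\eps>0$ and $C_1$ with the following property. Let $k\geq C_1$, $\lambda\geq2$ and $r\eqdef C_1k\log\lambda$. Let $F$ be a $q$-screen in $\Z^d$, let $F_0\subseteq F$ have diameter at most $\lambda k$, and let $\Omega$ be the $r$-neighbourhood of $F_0$. If $M$ is $(k,\eps)$-calm on $\Omega$, then changing $M$ inside $\Omega$ gives a tiling $M'$ with $M'\cap F\subseteq M\setminus F_0$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $q$. Among the tilings that differ from $M$ only inside $\Omega$ and satisfy $M'\cap F\subseteq M$, choose $M'$ with the fewest dimers in $F_0$. Suppose that it has such a dimer $bw$, with $b$ black.

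Call an edge \emph{permitted} if it lies in neither $F_0$ nor $F\setminus M$. Inside $\Omega$, direct the dimers of $M'$ from white to black, and the other permitted edges from black to white. Let $U$ be the set reachable from $b$. Then $w\notin U$, since otherwise switching an alternating cycle would improve $M'$.

Let $\Gamma$ be the set of all edges inside $\Omega$ with exactly one end in $U$. For $e\in\Gamma$, put $s(e)=1$ if that end is black and $s(e)=-1$ otherwise. In the first case $e$ is a dimer of $M'$ or is not permitted. In the second case $e\notin M'$. Hence, on $\Gamma$,
\begin{equation}\label{eq:signs}
s(M'-x)\geq0,\qquad s(M'-x)\geq\tfrac1q\ \text{ off }F,\qquad s(M-M')\leq0\ \text{ off }F_0.
\end{equation}
The detour of an edge of $\Gamma\cap F$, if it stays in $\Omega$, contains an edge of $\Gamma\setminus F$. Each edge lies on at most $C$ detours.

We first estimate the size of $\Gamma$. Let $Q\subseteq\Omega$ be a cube. The net flow of $j_{M'}-j_x$ out of $U\cap Q$ is zero. By \eqref{eq:signs}, the number of edges of $\Gamma\setminus F$ inside $Q$ is at most $q$ times the number of edges from $U\cap Q$ to the outside of $Q$. The same holds with $Q\setminus U$ in place of $U\cap Q$. Let $N$ be the number of edges of $\Gamma$ within distance $3r/4$ of $F_0$. Covering by cubes of side $k$ and using detours, we get
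\begin{equation}\label{eq:upper}
N\leq C(\lambda+r/k)^dk^{d-1}.
\end{equation}
Next, let $V(t)$ be the number of vertices of $U$ within distance $t$ of $b$. The same bound and the isoperimetric inequality give
\[ V(t)^{1-1/d}\leq C\big(V(t+q)-V(t-1)\big)\qquad(1\leq t\leq k). \]
Since $V(1)\geq1$, it follows that $V(k)\geq ck^d$. The same argument applies to the complement of $U$, which contains $w$. By the isoperimetric inequality in a cube, at least $ck^{d-1}$ edges of $\Gamma$ lie within distance $k$ of $b$.

Now let $L\eqdef C_2k$ for a large constant $C_2$, and define
\[ \delta\eqdef e^{-r/(2L)},\qquad\chi(e)\eqdef\big(e^{-\operatorname{dist}(e,F_0)/L}-\delta\big)^+,\qquad T\eqdef\sum_{e\in\Gamma}\chi(e). \]
We will take $C_1$ much larger than $C_2$, so $T\geq ck^{d-1}$.

The flow $j_M-j_{M'}$ is divergence-free and supported inside $\Omega$, so $\sum_\Gamma s(M-M')=0$. Since $\chi$ is maximal on $F_0$, \eqref{eq:signs} gives $\sum_\Gamma\chi s(M-M')\geq0$. Let $\alpha$ be the flow of size $\chi(e)$ out of $U$ along each $e\in\Gamma$. Then
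\[ \langle j_M-j_x,\alpha\rangle=\sum_\Gamma\chi s(M-x)\geq\frac1q\sum_{\Gamma\setminus F}\chi\geq cT-C\delta N. \]
The last step uses $\chi(e)\leq2\chi(e')+\delta$ for $e'$ on the detour of $e$.

The flow $\alpha$ is $\chi$ times a gradient. On a square containing $e$, the oscillation of $\chi$ is at most $C(\chi(e)+\delta)/L$. Hence $\|\curl\alpha\|_1\leq C(T+\delta N)/L$, and Proposition~\ref{p:smooth} gives
\[ \langle j_M-j_x,\alpha\rangle\leq\Big(\eps+\frac qk\Big)T+\frac C{C_2}(T+\delta N). \]
For small $\eps$ and large $C_2$ and $k$, the two bounds give $T\leq C\delta N$. By \eqref{eq:upper},
\[ c\leq\lambda^{-C_1/(2C_2)}(\lambda+C_1\log\lambda)^d. \]
This is false for all $\lambda\geq2$ when $C_1$ is large.
\end{proof}

\subsection{Cells}

A \emph{block} is a cube $[2]^d+2v$. A \emph{wall} is the set of edges crossing a coordinate hyperplane that runs between blocks. A \emph{grid of size $W$} is a choice of walls in every direction, with gaps between $W$ and $2W$. It divides a torus into boxes, called \emph{cells}, which meet along \emph{facets}.

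A \emph{gate} is a pair of edges of a wall that lie in a unit square whose other two edges lie inside blocks. Its two edges carry currents of opposite signs when used as dimers. Given an even $g$, and $W\geq100g$, choose on each facet a maximal family of gates at distance at least $4g$ from each other and from the other walls. Each facet then has at least $c(W/g)^{d-1}$ gates.

The set $F$ of wall edges outside these gates is a $q$-screen with $q\leq Cg$. Detours pass through the nearest gate. To construct $x$, first give weight $1/d$ to every edge inside a block. Then consider each square that has two edges inside blocks and two edges between blocks, the latter not in $F$. Move weight $1/(2d^2)$ from the former edges to the latter. All weights off $F$ now lie in $[1/(2d^2),1/d]$. The initial current is $2$-periodic with mean zero, and each square adds a circulation, so $|j_x^k|\leq C/k$. The same construction applies to a single wall of $\Z^d$.

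\begin{proposition}\label{p:cell}
Let $g$ be a sufficiently large even constant, and let $W\geq100g$. Let $B$ be a box made of blocks, with sides between $W-2$ and $2W$. Let $Y$ be a set of vertices on its faces, with equally many of each colour. Suppose that each $y\in Y$ is at distance at least $3g$ from the rest of $Y$ and from the other faces. Then $B\setminus Y$ has a tiling.
\end{proposition}

\begin{proof}
Let $B'$ be $B$ without its outer shell of thickness $g$. For each $y\in Y$, choose a cube $Q_y\ni y$ of side $g$, made of blocks and contained in the shell. These cubes are disjoint, and the rest of the shell is tiled block by block.

Let $y'$ be a vertex of the opposite colour on the inner face of $Q_y$. By Gomory's argument, $Q_y\setminus\{y,y'\}$ has a tiling, because the two vertices cut a Hamiltonian cycle of $Q_y$ into even paths. Match $y'$ to its neighbour in $B'$, and average over $y'$. Each boundary vertex of $B'$ is now covered with weight at most $a\eqdef2g^{1-d}$, and the two colours receive equal total weight.

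The construction above, with no gates, gives a fractional tiling of $B'$ whose weights are at least $1/(2d^2)$. We must correct it by a flow with prescribed divergence, which has size at most $a$, is supported on the boundary, and sums to zero. First spread each boundary source evenly along the line normal to its face. This leaves sources of size at most $Ca/W$. Then average the sources along lines in each direction in turn. The total flow has size at most $Ca$, which is less than $1/(2d^2)$ for large $g$. So $B\setminus Y$ has a fractional tiling, and hence a tiling.
\end{proof}

We fix such a $g$ for all grids. A cell is \emph{sealed} if every dimer leaving it belongs to a gate, and none of its gates holds two dimers.

\begin{proposition}\label{p:seal}
There are $\eps_0>0$ and an even integer $\Lambda$ such that the following holds for all large $k$. Put $W\eqdef\Lambda k$, and take a grid of size $W$ in a torus with sides at least $20W$. Let $M$ be $(k,\eps_0)$-calm within distance $W$ of a set $\cA$ of cells. Then $4W$-moves, changing $M$ only within distance $W$ of $\cA$, lead to a tiling in which every cell of $\cA$ has these properties:
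\begin{enumerate}
\item it is sealed;
\item the current through each of its facets is, in absolute value, at most half the number of gates in that facet;
\item no hop touches its bottom floor.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\eps$ from Proposition~\ref{p:clear}, reduced if necessary to be small compared with $g^{1-d}$. Put $\eps_0\eqdef\eps/2$. Colour the cells with $m\eqdef3^d$ colours so that cells of equal colour do not touch. For $0\leq s\leq m$, put
\[ k_s\eqdef k\lceil C_3\log\Lambda\rceil^s,\qquad r_s\eqdef C_1k_s\log(3\Lambda), \]
where $C_3$ is a large constant. As $\Lambda$ grows, $(k_m+r_m)/W$ tends to zero.

At stage $s=0,\dots,m-1$, treat each cell of $\cA$ of colour $s$. Apply Proposition~\ref{p:clear} at scale $k_s$, with $\lambda=3\Lambda$ and with $F_0$ the edges of $F$ leaving that cell. These applications are far apart and do not interact.

To check the hypothesis, note that an average over a cube of side $k_s$ is a mean of averages over cubes of side $k$. All earlier changes lie within distance $r_{s-1}$ of the walls. They alter such an average by at most $Cr_{s-1}/k_s\leq\eps/2$. So the tiling is $(k_s,\eps)$-calm where required.

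No stage creates a dimer in $F$. After the last stage, flip every gate of a cell of $\cA$ that holds two dimers. This gives (1). The tiling is now $(k_m,\eps)$-calm on the facets of these cells. Apply Proposition~\ref{p:smooth} with $\alpha$ the unit flow across a facet. The current through the facet is at most $\eps(2W)^{d-1}+Ck_mW^{d-2}$ in absolute value, which gives (2).

For (3), let $Y$ be the set of vertices of a cell that are matched outside it. It has equally many vertices of each colour. Remove the two bottom floors of the cell, and raise the vertices of $Y$ in the bottom floor by two. Tile the resulting box, minus these vertices and the rest of $Y$, by Proposition~\ref{p:cell}. The vertices of the cell that are still uncovered form one vertical dimer in each column.
\end{proof}

\begin{theorem}\label{th:calm}
Let $k$ be large, and consider a torus with sides at least $20\Lambda k$. Two tilings that have the same flux and are $(k,\eps_0)$-calm everywhere are connected by $4\Lambda k$-moves.
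\end{theorem}

\begin{proof}
Apply Proposition~\ref{p:seal} to both tilings, with $\cA$ the set of all cells. The currents through the facets form integer divergence-free flows $\varphi,\varphi'$ on the torus of cells.

By Proposition~\ref{p:cell}, every divergence-free assignment of values $0,\pm1$ to the gates is realized by a tiling. Two sealed tilings with equal facet currents are connected by $4W$-moves: change the gates one facet at a time, retiling the two adjacent cells, and then retile each cell. In the same way, one move adds a unit circulation around four cells, provided that no facet current exceeds the number of gates.

The fluxes agree, so $\varphi'-\varphi=\partial a$ for an integer function $a$ on the squares of the torus of cells. Follow $\lfloor ta\rfloor$ as $t$ goes from $0$ to $1$, changing one entry by one at a time. Every intermediate flow is within $4d$ of a convex combination of $\varphi$ and $\varphi'$. By Proposition~\ref{p:seal}(2), the number of gates is never exceeded.
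\end{proof}

\section{Entropy}\label{sec:ent}

The tilings of $\Z^d$ form a subshift of finite type, which we consider under the action of $(2\Z)^d$. Entropies and mean currents are taken per vertex, and $h$ denotes the topological entropy.

For $d=3$, the next proposition follows from the strict concavity theorem of \cite{CSW}. The idea of reversing infinite paths at random is theirs.

\begin{proposition}\label{p:zero}
Every ergodic measure of maximal entropy has mean current zero.
\end{proposition}

\begin{proof}
Suppose that such a measure has mean current $s$, where we may assume that $s_d>0$. Take two independent samples, and translate the second by $e_1$, which reverses its mean current. By Fact~\ref{f:perm}, the pair is a restricted permutation $\pi$ with mean displacement $2s$. Reverse each orbit of $\pi$ independently with probability $\frac12$. Call the resulting permutation $\sigma$, and its tilings $M_1,M_2$.

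We view these permutations from a uniform vertex $o\in[2]^d$. Moving the viewpoint one step along its orbit preserves the law. By Birkhoff's theorem, every orbit of $\sigma$ almost surely has a two-sided velocity
\begin{equation}\label{eq:vel}
V(v)\eqdef\lim_{t\to+\infty}\frac{\sigma^t(v)-v}t=\lim_{t\to-\infty}\frac{\sigma^t(v)-v}t.
\end{equation}
It equals the velocity under $\pi$ times a fair sign. Hence $\rho\eqdef\E V_d(o)^+\geq s_d>0$.

The pair $(M_1,M_2)$ has the maximal entropy $2h$. To see this, condition on the unoriented edges of the orbits that meet a cube of side $k$. These are the same for $\pi$ and $\sigma$. Suppose that they form $m$ cycles of length greater than two inside the cube. The conditional entropy of $\pi$ in the cube is at most $m\log2+O(k^{d-1})$, and that of $\sigma$ is at least $m\log2$. By Fact~\ref{f:LR}, almost surely \emph{every} pair that differs from $(M_1,M_2)$ in finitely many edges also satisfies \eqref{eq:vel}.

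Next we show that the average currents of $M_1$ and $M_2$ over $[k]^d$ tend to zero in probability. Their sum does not change under reversals, so it tends to $s-s=0$. Their difference is the average of $(\sigma^t(v)-v)/t$, up to $O(t/k)$. So it suffices to treat the average of $V$. An orbit with $V\neq0$ has density zero, and distinct orbits have independent signs. By dominated convergence, the variance of this average tends to zero. Approximating by boundedly many smaller cubes, we conclude the following. For fixed $\eps$ and $\lambda$, with probability tending to one, both tilings are $(k,\eps)$-calm within distance $2\lambda k$ of the origin.

Choose, in this order, a small $\theta>0$ and large integers $g',t,\lambda$, and then let $k\to\infty$. Put
\[ W\eqdef\lambda k,\qquad H\eqdef\lfloor\theta W\rfloor,\qquad B\eqdef[-W,W)^{d-1}\times[-H,H). \]
Let $F$ be the wall between floors $-1$ and $0$, with gates of spacing parameter $g'$ removed. Let $F_0$ be its part inside $B$. With probability tending to one, Proposition~\ref{p:clear} applies to both tilings, with $r=C_1k\log(2\lambda)$. It gives a permutation $\sigma'$ that uses no edge of $F_0$. It agrees with $\sigma$, as does its inverse, wherever $|v_d|>r+1$.

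Let $S$ be the union of the orbits of $\sigma'$ with positive vertical velocity, and put
\[ X\eqdef\sum_{v\in S\cap B}(\sigma'(v)-v)_d. \]
The steps of these orbits form a divergence-free flow. Its current through the wall inside $B$ is at most $C(W/g')^{d-1}$. Its current through any other horizontal section of $B$ differs from this by at most $CHW^{d-2}$. Thus
\begin{equation}\label{eq:X}
X\leq\big(Cg'^{1-d}+C\theta+o(1)\big)|B|.
\end{equation}

On the other hand, $S$ is invariant under $\sigma'$, so
\[ X=\sum_{v\in B}\mathbf 1_S(v)\frac{(\sigma'^t(v)-v)_d}t+O(tW^{d-1}). \]
Call $v$ \emph{regular} if two conditions hold. First, $(\sigma^t(v)-v)_d/t$ is within $\theta$ of $V_d(v)$. Second, if $V_d(v)\neq0$, one half-orbit of $v$ under $\sigma$ stays above height $v_d-t$, and the other stays below $v_d+t$. For large $t$, a vertex is regular with probability at least $1-\theta$.

Let $v$ be regular, with $|v_d|>r+t+1$. Then $\sigma'^t(v)=\sigma^t(v)$. If $V_d(v)\neq0$, one half-orbit of $v$ is the same for $\sigma$ and $\sigma'$. Since $\sigma'$ satisfies \eqref{eq:vel}, in that case $v\in S$ exactly when $V_d(v)>0$. So $v$ contributes at least $V_d(v)^+-\theta$ to the last sum. Any other vertex contributes at least $V_d(v)^+-2$. Taking expectations and using \eqref{eq:X}, we obtain
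\[ \rho\leq Cg'^{1-d}+C\theta+\frac{CC_1\log(2\lambda)}{\theta\lambda}+o(1). \]
Our choice of parameters makes the right side smaller than $\rho$, a contradiction.
\end{proof}

For even $k$, call a cube $[k]^d+kv$ \emph{$\eps$-bad} if, in some direction, the currents on the edges inside it have sum greater than $\eps k^d$ in absolute value. This property is invariant under reflections.

\begin{proposition}\label{p:peierls}
For every $\eps>0$ there are numbers $p_k\to0$ with the following property. If $k$ is even and $2k$ divides $n$, then $m$ given cubes of $\T_n$ are all $\eps$-bad with probability at most $p_k^m$.
\end{proposition}

\begin{proof}
A \emph{pattern} records the direction of the dimer at each vertex of $[k]^d$ in some tiling of $\Z^d$. Let $N_k\geq e^{hk^d}$ be the number of patterns, and let $N_k'$ be the number of bad ones.

We claim that $\limsup k^{-d}\log N'_k<h$. Otherwise, along a subsequence, at least $e^{(h-o(1))k^d}$ patterns are bad in one fixed direction and with one fixed sign. Fill the cubes of $\Z^d$ with independent uniform patterns of this kind, and average over the translations in $(2\Z)^d$. Any weak limit is supported on tilings and has nonzero mean current. By upper semicontinuity, its entropy is $h$. One of its ergodic components contradicts Proposition~\ref{p:zero}.

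Some set of dimers leaving the cube is shared by at least $2^{-2dk^{d-1}}N_k$ patterns. Repeat this set over $\T_n$ by reflections, and fill each cube independently. This gives at least $(2^{-2dk^{d-1}}N_k)^{(n/k)^d}$ tilings. At most $(N'_k)^{(n/k)^d}$ tilings have all cubes bad. By Fact~\ref{f:chess}, we may take $p_k\eqdef2^{2dk^{d-1}}N'_k/N_k$.
\end{proof}

\section{Typical Tilings}\label{sec:main}

A typical tiling is not calm everywhere at any fixed scale. We use its calm parts to create idle floors, and then use these floors to work at a scale where it is calm everywhere.

\begin{theorem}\label{th:main}
For every $d\geq3$ there is an integer $K$ with the following property. For every sufficiently large multiple $n$ of $K$ there is a set $\cG_n$, containing all but a proportion $\exp(-n^{1/(4d)})$ of the tilings of $\T_n$, such that two tilings in $\cG_n$ are connected by $K$-moves if and only if they have the same flux.
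\end{theorem}

\begin{proof}
Put $\eps\eqdef\eps_0/4$, and let $k$ be a large even constant. Fix an integer $a$, independent of $k$, such that a cube of side $ak$ meeting no $\eps$-bad cube has average currents at most $\eps_0$. Put $W\eqdef\Lambda ak$, and let $K\geq\max(4W,R_0)$ be a multiple of $2k$. Fix a grid of size $W$ in $\T_n$.

Call a cell \emph{good} if no $\eps$-bad cube lies within distance $2W$ of it. Proposition~\ref{p:seal} applies at scale $ak$ to any set of good cells. Among any $m$ cells, at least $cm$ have disjoint $3W$-neighbourhoods, and each neighbourhood contains at most $(C\Lambda a)^d$ cubes. By Proposition~\ref{p:peierls}, the probability that none of $m$ given cells is good is at most $p^m$, where $p\to0$ as $k\to\infty$.

Put $m\eqdef\lceil n^{1/(4d)}\rceil$. Let $\cG_n$ be the set of tilings that satisfy the following conditions.
\begin{itemize}
\item[(a)] Take one cell in each of $m$ consecutive layers of cells, with successive cells at distance at most $10W$. Then at least three of these cells are good.
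\item[(b)] Every cube $[mk]^d+kv$ contains at most $\eps m^d$ bad cubes.
\end{itemize}
These conditions fail with probability at most
\[ n^dC^mm^2p^{m-2}+n^d2^{m^d}p_k^{\eps m^d}, \]
which is less than $e^{-m}$ when $k$ is large and then $n$ is large.

Put $\ell\eqdef\lceil n^{4/5}\rceil$. Choose $\ell$ slabs, each made of $m$ consecutive layers, at distance at least $n^{1/5}/2$ from one another. Given $M\in\cG_n$, apply Proposition~\ref{p:seal} to the good cells in these slabs.

Suppose that a slab with $H$ floors now contains a chain of $H-2$ hops. In each layer, take a cell touched by the first hop of the chain in that layer. Successive cells are at distance at most $10W$. The chain misses only two floors. So in all but two layers, this first hop lies in the bottom floor, and by Proposition~\ref{p:seal}(3) its cell is not good. This contradicts (a).

By Proposition~\ref{p:compress}, we can therefore make two consecutive floors idle in every slab. Delete them, and call the resulting tiling $M^-$. It has height $n-2\ell$ and the same flux as $M$. Moreover, $M$ is connected to $(M^-)^{+\ell}$ by $K$-moves.

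Let $b$ be a large integer constant. A cube of side $bm$ meets the $W$-neighbourhood of at most one slab. Apart from a proportion $O(W/b)$ of its volume, it is a union of unchanged cubes as in (b), translated by even vectors. Each of these has average currents at most $2\eps+1/k$. Hence $M^-$ is $(bm,\eps_0)$-calm everywhere.

Now let $M,M'\in\cG_n$ have the same flux. By Theorem~\ref{th:calm}, $M^-$ and $M'^-$ are connected by $R$-moves with $R=4\Lambda bm$. Since $R^{3d}=O(n^{3/4})$, we have $R^{3d}\leq\ell$ for large $n$. By Proposition~\ref{p:window}, flips and trits connect $(M^-)^{+\ell}$ to $(M'^-)^{+\ell}$. So $M$ and $M'$ are connected by $K$-moves. The converse is the invariance of the flux.
\end{proof}

\begin{corollary}\label{cor:main}
Let $n$ be a sufficiently large multiple of $K$.
\begin{enumerate}
\item All but a proportion $\exp(-\frac12n^{1/(4d)})$ of the tilings with zero flux are connected by $K$-moves to the columnar tiling.
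\item There is $\ell$, depending only on $d$, such that $M^{+\ell}$ and $M'^{+\ell}$ are connected by flips and trits whenever $M,M'\in\cG_n$ have the same flux.
\end{enumerate}
\end{corollary}

\begin{proof}
The columnar tiling has no bad cube, so it lies in $\cG_n$. For (1), it therefore suffices to show that $\PP(\Flux=0)\geq n^{-C}$.

Cut the torus into halves perpendicular to $e_1$, and condition on the crossing dimers. These determine $\Flux_1$. In each half, sum the currents in each of the other directions. The first half's vector and the negative of the second half's vector are independent and identically distributed, and they take at most $n^C$ values. They therefore agree with probability at least $n^{-C}$. This gives $\PP(\Flux=0)\geq n^{-C}\PP(\Flux_1=0)$. Cutting perpendicular to $e_2$ instead gives $\PP(\Flux_1=0)\geq n^{-C}$.

For (2), take $\ell=K^{3d}$ and apply Proposition~\ref{p:window} to each $K$-move.
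\end{proof}

\section{Further questions and comments}

We list what our argument leaves open.
\begin{enumerate}
\item Flips and trits: The experiments of \cite{FKMS} suggest that, for $d=3$, one may take $\ell=0$ in Corollary~\ref{cor:main}. We have not proved this. We need larger moves only to create the idle floors.
\item Other side lengths and boundaries: We use periodicity and the divisibility of $n$ to apply the chessboard estimate. Does Proposition~\ref{p:peierls} hold for every even $n$, and for boxes with free boundary?
\item Rates: Our constant $K$ is not explicit, because Proposition~\ref{p:peierls} is proved by compactness. How large is it? Does the dynamics mix in polynomial time on the giant component?
\end{enumerate}

\end{document}
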